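# On converging shock waves and stable naked singularities for the Einstein–Euler system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spherically symmetric Einstein–Euler system with $p=k\rho$ forms a naked singularity from an open set of asymptotically flat data containing one shock, for every $k\in(0,1)$. The shock converges to the centre, and its Lorentz factor and the curvature behind it blow up at explicit rates. No trapped surface and no second shock appears. In Minkowski space, the same proof gives a stable relativistic counterpart of Guderley's converging shock. The argument combines regular passage through a sonic point with barrier functions along characteristics.

## 1. Introduction

Whether pressure prevents a collapsing fluid from forming naked singularities is a long-standing question raised by Penrose's weak cosmic censorship conjecture. For dust, Christodoulou [3] showed that naked singularities form stably in spherical symmetry. For the pressure law $p=k\rho$, Ori and Piran [18] found self-similar naked singularities numerically. Guo, Hadžić and Jang [9] constructed such spacetimes rigorously, with asymptotically flat ends, for sufficiently small $k$. Since the conjecture concerns generic data, the decisive issue is stability. There is numerical evidence of radial stability for small $k$ [11], but to our knowledge no open set of data for this system has been shown to form a naked singularity.

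A fluid can also concentrate energy through a converging shock. In Newtonian gas dynamics this is Guderley's problem [8], solved rigorously by Jang, Liu and Schrecker [14]. They determine the similarity exponent by smooth passage through a sonic point, and then use barriers to continue the flow up to collapse. In special relativity, Hidalgo and Mendoza [12] and Sari [20] derived self-similar descriptions of a thin layer behind an ultra-relativistic converging shock. These solve only a limiting system. In this paper we carry the two ideas of [14] over to the full time-dependent relativistic equations, and we show that the resulting singularity is naked and stable.

The Einstein–Euler system is
$$\mathrm{Ric}-\tfrac12\mathrm{Scal}\,g=8\pi T,\qquad \operatorname{div}T=0,\qquad T=(1+k)\rho\,U\otimes U+k\rho\,g,\tag{1.1}$$
where $\rho>0$ is the energy density, $U$ is the four-velocity, and $\sqrt k\in(0,1)$ is the sound speed. We use Bondi coordinates, in which the level sets of $u$ are outgoing light cones:
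$$g=-N^2(1-\mu)\,du^2-2N\,du\,dr+r^2d\sigma_{\mathbb S^2}^2 .\tag{1.2}$$
Here $r\mu/2$ is the Hawking mass. We write
$$L=\partial_r,\qquad \underline L=\frac2N\partial_u-(1-\mu)\partial_r,\qquad U=\frac{\underline L+EL}{2\sqrt E},\tag{1.3}$$
so that small $E>0$ means fast infall. The shock is a curve $r=R(u)$ tangent to $\underline L+\Sigma L$, and its Lorentz factor is of size $\Sigma^{-1/2}$.

There are two main difficulties. First, there is no exact self-similar solution to perturb, because the layer behind the shock shrinks faster than $R$. Second, nakedness is a global property. The flow must be controlled from this layer out to null infinity, up to the future light cone of the collapse point.

**Theorem 1.1 (Informal statement).** *Let $k\in(0,1)$. Among spherically symmetric, asymptotically flat data for (1.1) with a single shock, there is a nonempty open set whose developments form a naked singularity. The shock reaches the centre, and the density behind it blows up like $R^{-m}$, where*
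$$m=\frac{4\sqrt k\,(1+k)}{(1+\sqrt k)^3}.$$

The precise statement is Theorem 2.4. For $k=\frac13$ we get $m=12\sqrt3-20$, the value predicted in [20].

Our data already contain a strong shock, and openness refers to spherically symmetric single-shock data, as in the Newtonian stability theorem [5]. We make no claim about smooth data or non-radial perturbations. The singularity is gravitationally weak, in the sense that $\mu\to0$ there although the curvature is unbounded.

We close with some related work. For the scalar field, Christodoulou constructed naked singularities and proved their instability [4], while Singh and Zheng [22] proved stability in a Hölder class at the threshold regularity. Instability of fluid naked singularities under $C^{1,\alpha}$ gravitational perturbations is studied in [16]. Weak solutions of (1.1) in spherical symmetry are constructed in [1, 7]. In the Newtonian setting, radial stability is known for the Larson–Penston collapse [10] and, with computer assistance, for Guderley's shock when $1<\gamma\le\frac53$ [5]. Guderley's shock can also arise from shock-free data [6]. Smooth special-relativistic implosions are constructed in [21].

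## 2. Basic structure of the characteristic system and main result

### 2.1. Riemann invariants and their derivatives

The following constants depend only on $k$:
$$\kappa=\frac{1-\sqrt k}{1+\sqrt k},\quad \alpha=1-\kappa,\quad q=\frac{1+\kappa^2}{1-\kappa^2},\quad m=\alpha(1+\kappa^2),\quad \lambda=1+m,$$
$$b=m+\frac{\alpha^2}\kappa,\quad \delta=2-2q\alpha=\frac{2\kappa\alpha}{1+\kappa},\quad W_*=\alpha^2-\kappa=\kappa(b-\lambda),\quad K=2+\frac{\alpha^2}{\kappa}.$$
We have $q>1$, $0<\delta<\min(m,1)$ and $W_*<1$. Moreover, $W_*>0$ exactly when $k>\frac15$.

We use the Riemann invariants of [23], shifted by a multiple of $\log r$:
$$A=\frac{\log\rho}{2q}+\alpha\log r-\frac12\log E,\qquad B=A+\log E.$$
Gravity enters through $\mu$ and the quantities
$$\varrho=4\pi r^2\rho=4\pi r^\delta e^{2qA}E^q,\qquad \Theta=\frac{(1+k)\varrho}{E},\qquad \Omega=\mu-(1-k)\varrho .\tag{2.1}$$
We put $\chi=|\mu|+\Theta+\varrho$ and
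$$\partial=r\partial_r,\qquad X_A=r(\underline L+\kappa EL),\qquad X_B=r(\underline L+\kappa^{-1}EL).$$
The integral curves of $X_A$ and $X_B$ are the ingoing and outgoing sound rays. We call them $A$- and $B$-characteristics.

**Lemma 2.1.** *The $(L,L)$ and $(L,\underline L)$ components of the Einstein equations, together with the Euler equations, are equivalent to*
$$\partial\log N=\Theta,\qquad \partial\mu=-\Omega+(1-\mu)\Theta,\tag{2.2}$$
$$X_AA=-\alpha^2E+\gamma_A,\qquad X_BB=\frac{\alpha^2}\kappa+\gamma_B,\tag{2.3}$$
*where $\gamma_A=\Omega+\kappa E\Theta$ and $\gamma_B=-\Omega-\kappa^{-1}(E\Theta+\alpha^2\mu)$.*

The proof is in Appendix A. We next derive Riccati equations, in the manner of Lax [15], for
$$P=\partial A,\qquad Q=\partial B.$$
Note that $\partial\log E=Q-P$.

**Lemma 2.2.** *Wherever $\chi\le1$,*
$$X_AP=-E(Q-P)(\kappa P+\alpha^2)-(1-\kappa E)P+\alpha^2E+O\big(\chi(1+|P|+E|Q|)\big),\tag{2.4}$$
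$$X_BQ=-\frac E\kappa(Q-P)Q-\Big(1-\frac E\kappa\Big)Q-\frac{\alpha^2}\kappa+O\big(\chi(1+|P|+|Q|)\big),\tag{2.5}$$
$$\begin{aligned}X_A\log E&=\tfrac{\alpha^2}{\kappa}+\alpha^2E-(\kappa^{-1}-\kappa)EQ+O(\chi),\\ X_B\log E&=\tfrac{\alpha^2}{\kappa}+\alpha^2E-(\kappa^{-1}-\kappa)EP+O(\chi).\end{aligned}\tag{2.6}$$

*Proof.* By (2.2), $r[L,\underline L]=-\Theta\underline L-\Omega L$. Hence
$$[\partial,X_A]=(1-\Theta)X_A+\big(1-\mu-\kappa E+\kappa E\Theta-\Omega+\kappa E(Q-P)\big)\partial,$$
and the same holds for $X_B$ with $\kappa^{-1}$ in place of $\kappa$. We apply these identities to $A$ and $B$ and use (2.3). The error terms are bounded using $\partial\mu=O(\chi)$, $\partial\varrho=\varrho(\delta+qP+qQ)$ and $E\Theta=(1+k)\varrho$. Finally, (2.6) follows from (2.3) and $X_B-X_A=(\kappa^{-1}-\kappa)E\partial$. ∎

### 2.2. Jump conditions and the sonic point

Subscripts $-$ and $+$ denote values ahead of and behind the shock. Ahead of it we prescribe an *interior solution*. This is a smooth solution of (1.1) of the form (1.2) with a regular centre, defined for $r\in[0,1]$ and retarded time $w\in[0,3]$, with $N_-=1$ at $r=0$.

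The fluid velocities relative to the shock are $v_\pm=(E_\pm-\Sigma)/(E_\pm+\Sigma)$. The Rankine–Hugoniot conditions require continuity of
$$\frac{\rho v}{1-v^2}\qquad\text{and}\qquad\frac{\rho(v^2+k)}{1-v^2}.\tag{2.7}$$
Their nontrivial solution has $v_+v_-=k$. With $s=\Sigma/E_-$, it is
$$E_+=\Sigma\,h(s),\qquad \rho_+=\rho_-\frac{(1-s^2)h(s)}{s\,(h(s)^2-1)},\qquad h(s)=\frac{1+k-(1-k)s}{1-k-(1+k)s}.\tag{2.8}$$
Since $h(0)=(1+\kappa^2)/(2\kappa)$, for small $s$ we have
$$\kappa E_+<\Sigma<E_+,\qquad \Sigma<\kappa E_-.\tag{2.9}$$
Thus the Lax conditions hold, and the shock overtakes all interior sound waves. We may rewrite (2.8) as
$$A_+=\alpha\log R-\frac{\log\Sigma}{1+\kappa^2}+\frac{\log(\rho_-E_-)}{2q}+a(s),\qquad B_+=A_++\log\Sigma+\log h(s),\tag{2.10}$$
where $a$ is smooth near $0$. The first relation determines $\Sigma$ from $A_+$, and the second is then a boundary condition for $B$.

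We label the cones by the shock radius, setting $u=-2R$ and $\tau=-\log R$. The shock starts at $R=1$, $w=0$. This choice of gauge and continuity of the metric give, on the shock,
$$\mu=\mu_-,\qquad N(1-\mu-\Sigma)=1,\qquad \frac{dw}{d\tau}=\frac{2R}{N_-(1-\mu-\Sigma)}.\tag{2.11}$$
The *exterior problem* consists of (2.2) and (2.3) on $r\ge R$, together with (2.10) and (2.11).

**Lemma 2.3.** *A $C^{1,1}$ solution of the exterior problem, joined to the interior solution, is a weak solution of (1.1) with continuous metric and locally bounded curvature.*

This is also proved in Appendix A. In the exterior we use the variables
$$\phi=1-\frac Rr,\qquad z=\frac rR-1,\qquad W=\frac Ez,\qquad S=1-\mu-\frac1N .$$
Then $S=\Sigma$ on the shock and $\partial S=\Omega-\Theta S$. With
$$\nu_A=\phi+(1-\phi)\kappa E=\phi(1+\kappa W),\qquad \nu_B=\phi+(1-\phi)E/\kappa=\phi(1+W/\kappa),$$
a direct computation gives
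$$X_j\tau=\frac1{N(1-\phi)},\qquad X_j\phi=\nu_j-\mu\phi-S,\qquad j=A,B.\tag{2.12}$$

The following formal argument, found in [20] for $k=\frac13$, explains the exponent $m$. Suppose that $\Sigma$ is proportional to $R^{m'}$ with $m'>0$, and that $E=\Sigma\,\mathcal E(\xi)$, where $\xi=\phi/\Sigma$. In view of (2.10), take $A=(\frac{m'}{1+\kappa^2}-\alpha)\tau+\hat A(\xi)$. To leading order, (2.3) becomes
$$\big(\kappa\mathcal E-1+(1+m')\xi\big)\hat A'=\alpha-\frac{m'}{1+\kappa^2}.$$
The bracket is negative at $\xi=0$ by (2.9), and positive at $\xi=1$. Its zero is the sonic point, and regularity there forces $m'=m$. The equation for $B$ then reads
$$\mathcal E'=\frac{b\,\mathcal E}{\mathcal E/\kappa-1+\lambda\xi},\qquad \mathcal E(0)=h(0).\tag{2.13}$$

### 2.3. Main result and methodology

*Single-shock data* consist of an interior solution, a number $\Sigma>0$, and functions $A,B$ on the cone $\tau=0$, $r\ge1$, such that:

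- $P$ and $Q$ are bounded and Lipschitz in $\log r$;
- the jump conditions (2.10) hold at $r=1$;
- the usual first-order compatibility condition holds there, namely that the boundary condition for $B$, differentiated along the shock, agrees with (2.3).

We use the $C^2$ topology on interior solutions and the norm $\sup(|A|+|B|+|P|+|Q|)$ on differences of exterior data.

We divide the exterior into the *shock layer* $\phi\le\phi_1$, the *intermediate region* $\phi_1\le\phi\le\phi_2$, and the *far region* $\phi\ge\phi_2$. When $k\le\frac15$ we take $\phi_2=\phi_1$ and omit the intermediate region.

In the layer, the failure of (2.13) is measured by
$$F=b-DQ,\qquad D=E/\kappa-\Sigma+\lambda\phi .$$
In the intermediate region, the failure of invariance under dilations is measured by
$$f_A=\nu_AP+(1-\phi)\alpha^2E,\qquad f_B=\nu_BQ-(1-\phi)\alpha^2/\kappa .$$
Gradient variables that vanish on a family of special solutions were used in a similar way for Newtonian radial flows in [2]. Our barrier for $f_A$ and $f_B$ is
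$$\omega(\phi)=\eta\,\phi^{1/2}(1-\phi)^{-K}.$$

The positive constants $\phi_1,\phi_2,\eta,K_2,E_2$ depend only on $k$ and are fixed in Sections 4 and 5. The parameter $\varepsilon>0$ is chosen last. Let $\mathcal O_\varepsilon$ be the set of single-shock data satisfying the following conditions, where $\nabla=(\partial_w,\partial_r)$.

- **(I)** $\sup(|\log E_-|+|\log N_-|+|\nabla\log\rho_-|+|\nabla\log E_-|)<\varepsilon$ and $\sup|\mu_-|/r^2<\varepsilon^2$.
- **(D0)** $\Sigma<\varepsilon$ and $\sup_{r\ge1} r^3e^{2qA}<\varepsilon^2$.
- **(D1)** $|P|<K$ and $|F|<\sqrt\varepsilon$ in the layer.
- **(D2)** $|f_A|,|f_B|<\omega$ in the intermediate region.
- **(D3)** $\sup|P|,\ \sup|Q|<K_2$ and $\sup E<E_2$ in the far region.

**Theorem 2.4.** *Let $k\in(0,1)$ and let $\varepsilon>0$ be sufficiently small. Then $\mathcal O_\varepsilon$ is open and nonempty. Any smooth spherically symmetric solution with positive density near a point of its centre is, after rescaling, the interior solution of some data in $\mathcal O_\varepsilon$. For all data in $\mathcal O_\varepsilon$ the following hold.*

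*(i) The exterior problem has a unique $C^{1,1}$ solution for all $u\in[-2,0)$. The resulting spacetime is asymptotically flat and has no trapped spheres. More precisely, in the exterior,*
$$N=1+O(\varepsilon),\qquad |\mu|\lesssim\varepsilon r^\delta(1+r)^{-1-\delta},\qquad \rho\lesssim\varepsilon r^{\delta-2}(1+r)^{-3}.$$
*The functions $A,B$ have locally Lipschitz extensions to $\{u=0,\ r>0\}$.*

*(ii) Let $\Gamma$ be the Lorentz factor of the shock relative to the interior fluid. As $R\to0$, the quantities*
$$R^m\Gamma^2,\qquad R^m\rho_+,\qquad R^{2m}(\mathrm{Ric}_{ab}\mathrm{Ric}^{ab})_+$$
*have finite positive limits. For each $M>0$, uniformly in $0\le\xi=\phi/\Sigma\le M$,*
$$E/\Sigma=\mathcal E(\xi)+O_M(R^\delta),\qquad \rho/\rho_+=\big(\mathcal E(\xi)/\mathcal E(0)\big)^q+O_M(R^\delta),$$
*where $\mathcal E$ solves (2.13).*

*(iii) Future null infinity is incomplete. Every null geodesic leaving the initial cone at $r\ge3$ with tangent $\underline L$ has affine length at most $2$. It has no future endpoint in any globally hyperbolic extension with locally bounded density.*

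Statement (iii) is the criterion for a naked singularity used in [9, 19], for spacetimes with a shock.

**Remark 2.5.** Put $\mu=\Theta=\varrho=0$ throughout and drop the bound on $e^{2qA}$ in (D0). The proof then gives global existence for $u<0$, together with the assertions of (ii) about the fluid, for the relativistic Euler equations in Minkowski space. The interior state may be taken constant. This justifies the asymptotics of [20] for a radiation fluid, and extends them to every $k$.

The proof has three stages. In Section 4 we bound $P$ across the sonic point. This bound plays the role that analyticity plays in [14], since it forces the exponent $m$. In Section 5 we trap $W$, $f_A$ and $f_B$ by barriers and continue the solution to infinity. In Section 6 we show that gravity stays small and prove the theorem.

We repeatedly use the following *barrier argument*. Suppose $|Y|\le\mathfrak B$ in some region, and equality holds at a point whose backward $X$-characteristic initially stays in the region. Then $X(|Y|-\mathfrak B)\ge0$ at that point. To exclude equality, it therefore suffices to show that it would imply
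$$X(|Y|-\mathfrak B)<0.\tag{2.14}$$

Constants in $O(\cdot)$, $\lesssim$ and $\simeq$ depend only on $k$. Constants $C_*$ may also depend on $\phi_1,\phi_2,\eta,K_2,E_2$, but not on $\varepsilon$ or $\tau$.

## 3. Local solutions and basic setup

**Proposition 3.1.** *Consider single-shock data satisfying (I) and (D0), with $E$ bounded. The exterior problem has a unique solution on some interval $[0,\tau_0]$ for which the first and second derivatives of $A,B$ in $(\tau,\log r)$ are bounded. It continues past $\tau_1<\infty$ provided that, on $[0,\tau_1)$, we have $w\le\frac52$, $\Sigma$ stays in a compact subset of $(0,2\varepsilon]$, and $P,Q,E,r^3e^{2qA}$ are bounded.*

*Proof.* In the coordinates $\tau$ and $\ell=\log(r/R)\ge0$, the system (2.3) is
$$\partial_\tau A+\sigma_A\partial_\ell A=Ne^{-\ell}(\gamma_A-\alpha^2E),\qquad \partial_\tau B+\sigma_B\partial_\ell B=Ne^{-\ell}(\gamma_B+\alpha^2/\kappa).$$
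Here $\sigma_A=1+Ne^{-\ell}(\kappa E-1+\mu)$, and $\sigma_B$ has $\kappa^{-1}$ in place of $\kappa$. At $\ell=0$, (2.9) and (2.11) give $\sigma_A<0<\sigma_B$. So $A$ needs no boundary value, while that of $B$ is a smooth function of $(\tau,w,A_+)$ by (2.10).

The functions $N,\mu$ are found by integrating (2.2) outward. Since $\Theta,\varrho=O(r^{\delta-3})$, they depend Lipschitz continuously on $(A,B,w)$ in the supremum norm. Their derivatives of order $j\le2$ are controlled by those of $(A,B,w)$ of order at most $j$.

We now use the iteration of [17]. Freeze the coefficients at a given triple $(A,B,w)$, and solve successively for the new $A$, $w$ and $B$. Integration along characteristics bounds the $\ell$-derivatives of the new $A$ of order $j=1,2$ by their initial size plus $C\tau_0$. The equations then bound the other derivatives of order $j$ of the new $A$ and $w$, using only derivatives of order less than $j$ of the old triple. This controls the boundary value of $B$, and $B$ is estimated in the same way. Compatibility ensures that its first derivatives do not jump across the characteristic from the corner.

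For small $\tau_0$, the iteration thus preserves suitable bounds on derivatives up to order two. Subtracting the equations for two iterates shows that it contracts in the supremum norm. This gives existence and uniqueness. For the solution itself, the estimates are linear in the second derivatives, with coefficients controlled by the listed quantities. This gives the continuation criterion. ∎

The right sides of (2.4) and (2.5) are continuous, so these equations hold along every characteristic.

Fix data in $\mathcal O_\varepsilon$, and set
$$T_2=2\log(1/\phi_2),\qquad E_3=3E_2e^{\alpha^2T_2/\kappa}.$$
We assume the following bounds on an interval $[0,\tau_1]$, and will show that they hold strictly. The constant $\Lambda=\Lambda(k)$ is fixed in Proposition 4.3.

- **(B0)** $w\le3$, $\Sigma\le2\varepsilon$ and $\Theta+\varrho\le\varepsilon r^\delta(1+r)^{-3}$.
- **(B1)** $|P|\le K$ and $|F|\le\mathfrak B:=\Lambda\phi+\sqrt\varepsilon\,(2-R^\delta)$ in the layer.
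- **(B2)** $|f_A|,|f_B|\le\omega$ in the intermediate region.
- **(B3)** $|P|,|Q|\le2K_2$ and $E\le E_3$ in the far region.

We always take $\phi_1\le\frac12$, and $\phi_1,\varepsilon$ so small that $\mathfrak B\le b/2$ in the layer.

**Lemma 3.2.** *Under (B0), we have $\chi\lesssim\varepsilon r^\delta(1+r)^{-1-\delta}$, $N=1+O(\varepsilon)$, $S=O(\varepsilon)$ and $w\le\frac52$. In the layer,*
$$N=1+O(\Sigma+\varepsilon R^\delta),\qquad S=\Sigma+O(\varepsilon R^\delta\phi).$$

*Proof.* By (2.2),
$$N=N_+\exp\int_R^r\Theta\,\frac{dr'}{r'},\qquad \partial_r(Nr\mu)=N\big(\Theta+(1-k)\varrho\big).$$
Together with (2.11), (I) and (B0), these give the bounds on $N$, $\mu$ and $\chi$, and hence $S=O(\varepsilon)$. In the layer $r\le2R$, so $\partial S=\Omega-\Theta S=O(\varepsilon R^\delta)$, which we integrate from the shock. Finally, $dw/d\tau\le\frac52R$ by (2.11). ∎

## 4. Solving through the sonic point: the shock layer

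The first lemma concerns a single cone. It uses only (B1), the jump conditions and $\Sigma\le2\varepsilon$.

**Lemma 4.1.** *If $\phi_1$ and $\varepsilon$ are small, then in the layer*
$$\Sigma<E\lesssim\Sigma+\phi,\qquad D\simeq E+\phi,\qquad Q\simeq D^{-1},\qquad Q>K.$$
*The implied constants do not depend on $\Lambda$.*

*Proof.* By (B1), $b/2\le DQ\le3b/2$. At the shock, $E=\Sigma h(s)>\Sigma$ and $D\lesssim\varepsilon$. We move outward for as long as $E\ge\Sigma$ and $D<b/(2K)$. There $D\ge\alpha E/\kappa+\lambda\phi$ and $Q>K\ge|P|$, so
$$0<\frac{dE}{d\phi}=\frac{E(Q-P)}{1-\phi}\le4EQ\lesssim1 .$$
Hence $\Sigma<E\lesssim\Sigma+\phi$ and $D\lesssim\varepsilon+\phi_1$. Both conditions therefore persist up to $\phi_1$. ∎

We now show that the bound on $P$ selects the exponent. A dot denotes $d/d\tau$ along the shock.

**Lemma 4.2.** *On the shock,*
$$\Sigma\le\varepsilon R^\delta,\qquad \dot\Sigma/\Sigma=-m+O(\varepsilon R^\delta),\qquad F=O(\varepsilon R^\delta).$$

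*Proof.* By (2.12), the derivative along the shock is
$$N\big(X_A+(\Sigma-\kappa E)\partial\big)=N(X_B-D\partial).$$
Since $|P|\le K$ and $E\lesssim\Sigma$, (2.3) gives $\dot A_+=O(\Sigma+\varepsilon R^\delta)$. On the other hand, $\dot w,\dot R=O(R)$, so (2.10) and (I) give
$$\dot A_+=-\alpha-\Big(\frac1{1+\kappa^2}+O(\Sigma)\Big)\frac{\dot\Sigma}\Sigma+O(\varepsilon R).$$
Thus $\dot\Sigma/\Sigma=-m+O(\Sigma+\varepsilon R^\delta)$. This is at most $-\delta$ for small $\varepsilon$, and the first two claims follow.

The second relation in (2.10) now gives $\dot B_+=-m+O(\varepsilon R^\delta)$. Comparing with $\dot B_+=N(\alpha^2/\kappa+\gamma_B-DQ)$, we obtain $DQ=b+O(\varepsilon R^\delta)$. ∎

**Proposition 4.3.** *For a suitable $\Lambda=\Lambda(k)$ and small $\phi_1,\varepsilon$, both inequalities in (B1) are strict.*

*Proof.* *Step 1: the bound on $P$.* We have $X_A\phi<0$ on the shock by (2.9), and $X_A\phi>0$ at $\phi=\phi_1$ by (2.12). Backward $A$-characteristics therefore stay in the layer.

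Suppose $|P|=K$ at some point. Then $\kappa P+\alpha^2$ has the sign of $P$, while $Q-P>0$ and $EQ\lesssim1$. By (2.4),
$$X_A|P|\le-(1-\kappa E)K+\alpha^2E+O(\varepsilon)<0,$$
because $E\lesssim\phi_1+\varepsilon$. By (2.14) and (D1), we conclude that $|P|<K$.

*Step 2: the bound on $F$.* Write $\mathcal R$ for any term of size $O(D^2+\varepsilon R^\delta D)$. From (2.6), (2.12) and Lemmas 3.2, 4.1 and 4.2,
$$X_BE=\frac{\alpha^2}\kappa E+\mathcal R,\qquad X_B\Sigma=-m\Sigma+\mathcal R,\qquad X_B\phi=\phi+\frac E\kappa-\Sigma+\mathcal R\ge\frac D{2\lambda}.\tag{4.1}$$
Consequently $X_BD=D+bE/\kappa+\mathcal R$. Equation (2.5) gives
$$X_BQ=-\frac{EQ^2}\kappa-Q+O(1+\varepsilon R^\delta Q).$$
Combining the two,
$$X_BF=-\frac{EQ}\kappa F+O(D+\varepsilon R^\delta),\tag{4.2}$$
with a constant independent of $\Lambda$. The first term has a favourable sign. For the barrier, (2.12) and (4.1) give
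$$X_B\mathfrak B\ge\frac{\Lambda D}{2\lambda}+\frac\delta2\sqrt\varepsilon R^\delta .$$
For $\Lambda$ large and $\varepsilon$ small, this exceeds the error in (4.2), so (2.14) holds. Backward $B$-characteristics end on the shock or on the initial cone. There $|F|<\mathfrak B$, by Lemma 4.2 and (D1). ∎

## 5. Solving to the right of the layer

### 5.1. Leaving the layer

On each cone $z\partial_z=\phi\,\partial$, so that
$$z\partial_z\log W=-1+\phi(Q-P).\tag{5.1}$$
The next lemma, like Lemma 4.1, concerns a single cone.

**Lemma 5.1.** *Let $\phi_1$ be small and fixed. At $\phi=\phi_1$, the following hold for all sufficiently small $\varepsilon$.*

*(i) If $k\le\frac15$, then $|P|,|Q|\lesssim1/\phi_1$, and $E$ is smaller than any number prescribed in advance.*

*(ii) If $k>\frac15$, then $|W-W_*|+|f_A|+|f_B|\lesssim\phi_1$.*

*Proof.* Let $z_1=\phi_1/(1-\phi_1)$. For $\Sigma\le z\le z_1$, Lemma 4.1 gives $W\lesssim1$ and $D/\phi\ge\lambda$. By (B1),
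$$\phi Q=\frac{b-F}{D/\phi}=\frac b{\lambda+W/\kappa}+O\big(z+\sqrt\varepsilon+\Sigma/z\big).\tag{5.2}$$
Substituting into (5.1),
$$z\partial_z\log W=\Phi(W)+O\big(z+\sqrt\varepsilon+\Sigma/z\big),\qquad \Phi(W)=\frac{W_*-W}{\kappa\lambda+W}.\tag{5.3}$$
The function $\Phi$ is strictly decreasing, since $W_*+\kappa\lambda=\kappa b>0$.

If $W_*>0$, we first bound $W$ from below. Choose $M_0=M_0(k)$ so that, for small $\phi_1$ and $\varepsilon$, the error in (5.3) is smaller than $\Phi(W_*/2)$ on $[M_0\Sigma,z_1]$. At $z=M_0\Sigma$ we have $W\ge1/M_0$. Hence $W\ge\min(1/M_0,W_*/2)$ on this interval.

Now fix $n>0$, and let $\overline W$ solve $z\partial_z\log\overline W=\Phi(\overline W)$ with $\overline W=W$ at $z=e^{-n}z_1$. Since $\Phi$ decreases,
$$|\log W-\log\overline W|(z_1)\lesssim z_1+n\sqrt\varepsilon+\varepsilon e^n/z_1 .$$
As $n\to\infty$, $\overline W(z_1)\to\max(W_*,0)$. The convergence is uniform, because the initial values are bounded above, and also bounded below when $W_*>0$. Taking first $n$ large and then $\varepsilon$ small proves the claims about $E=zW$ in (i) and about $W$ in (ii). The bounds on $P$ and $Q$ in (i) follow from (B1) and Lemma 4.1.

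In case (ii), $f_A=O(\phi_1)$ because $|P|\le K$ and $E\lesssim\phi_1$. By (5.2) and $b=\lambda+W_*/\kappa$, we have $\phi Q=1+O(\phi_1)$. Therefore
$$f_B=1+W_*/\kappa-\alpha^2/\kappa+O(\phi_1)=O(\phi_1).\qquad∎$$

### 5.2. The intermediate region for $k\in(\frac15,1)$

Let $1-\phi_2\le\kappa^2/2$. We choose $\eta$ so small that
$$\omega(\phi_2)\le\min\Big(\frac\kappa8,\ \frac{(1-\phi_2)\alpha^2}{2\kappa}\Big).\tag{5.4}$$
We then choose $\phi_1$ so small that Lemma 5.1(ii) implies
$$W<1\quad\text{and}\quad|f_A|,|f_B|<\omega\qquad\text{at }\phi=\phi_1.\tag{5.5}$$
This is possible because $W_*<1$ and $\omega(\phi_1)\ge\eta\phi_1^{1/2}$.

**Lemma 5.2.** *On any cone where (B2) and (5.5) hold, we have $W<1$ and $Q>0$ in the intermediate region. At $\phi=\phi_2$,*
$$|P|,|Q|<3,\qquad E\lesssim(1-\phi_2)^{\kappa/4-1}.$$

*Proof.* The definitions of $f_A$ and $f_B$ give
$$\phi P=\frac{f_A-\alpha^2\phi W}{1+\kappa W},\qquad \phi Q=\frac{\kappa f_B+\alpha^2(1-\phi)}{\kappa+W}.\tag{5.6}$$
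Thus $Q>0$ by (5.4). Moreover, (5.1) yields
$$z\partial_z\log W\le-1+\alpha^2\Big(\frac{1-\phi}{\kappa+W}+\frac{\phi W}{1+\kappa W}\Big)+\frac\kappa4 .$$
Since $\alpha^2\le1-\kappa$, the right side is negative at $W=1$. Hence $W=1$ is an upper barrier. Where $1-\phi\le\kappa^2/2$, the right side is at most $-\kappa/4$. It follows that $W(\phi_2)\lesssim(1-\phi_2)^{\kappa/4}$, which gives the bound on $E=zW$. The bounds on $P$ and $Q$ follow from (5.6). ∎

**Proposition 5.3.** *For small $\varepsilon$, the inequalities in (B2) are strict.*

*Proof.* By Lemma 5.2 and (5.6), $E$, $|P|$ and $|Q|$ are at most $C_*$ in this region. Put $\Pi=\kappa P+\alpha^2$. The calculation in Appendix B gives
$$X_Af_A=E\Pi\,(f_A-f_B)+O(C_*\varepsilon),\qquad X_Bf_B=\frac{EQ}\kappa(f_A-f_B)+O(C_*\varepsilon).\tag{5.7}$$
Also $X_j\omega=\omega'\nu_j+O(C_*\varepsilon)$, and $\omega'\nu_j\ge1/C_*$.

Suppose $|f_B|=\omega$ at some point. Since $|f_A|\le\omega$ and $Q>0$, we have $X_B|f_B|\le O(C_*\varepsilon)$ there. Hence (2.14) holds.

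Suppose instead that $|f_A|=\omega$. We use $\nu_A\Pi=\kappa f_A+\alpha^2\phi$ and $W/(1+\kappa W)^2\le1/(4\kappa)$ to obtain
$$\frac{E|\Pi|}{\nu_A}=\frac{W\,|\kappa f_A+\alpha^2\phi|}{\phi(1-\phi)(1+\kappa W)^2}\le\frac{\omega+\alpha^2\phi/\kappa}{4\phi(1-\phi)}.$$
On the other hand,
$$\frac{\omega'}\omega=\frac{(1-\phi)/2+K\phi}{\phi(1-\phi)}\ge\frac{1/2+\alpha^2\phi/\kappa}{\phi(1-\phi)}.$$
As $\omega\le\frac12$, we get $|X_Af_A|\le\frac12\omega'\nu_A+O(C_*\varepsilon)$, and (2.14) holds again.

Both families of characteristics have $X_j\phi>0$ here. Traced backward, they leave the region only through $\phi=\phi_1$ or $\tau=0$. There the inequalities are strict, by (5.5) and (D2). ∎

### 5.3. The far region

Let $c_2=c_2(k)$ be a small constant, fixed in the next proof. We choose the remaining parameters so that $K_2\ge K$,
$$K_2^2\,T_2E_3\le c_2,\qquad\text{and}\qquad |P|,|Q|<K_2,\quad E<E_2\quad\text{at }\phi=\phi_2.\tag{5.8}$$

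For $k\le\frac15$, we fix $\phi_1=\phi_2$, then take $K_2$ to be a large multiple of $1/\phi_1$, and then take $E_2$ small. Lemma 5.1(i) gives (5.8) for small $\varepsilon$.

For $k>\frac15$, we take $K_2=K+1$ and $E_2=C(k)(1-\phi_2)^{\kappa/4-1}$, as Lemma 5.2 permits. Then $K_2^2T_2E_3\lesssim(1-\phi_2)^{\kappa/4}$, so (5.8) holds if $\phi_2$ is close enough to $1$. This choice of $\phi_2$ depends only on $k$, and is made before those of $\eta$ and $\phi_1$.

**Proposition 5.4.** *For small $\varepsilon$, in the far region we have $|P|,|Q|\le K_2+1$ and $E\le\frac e3E_3$.*

*Proof.* Parametrize a characteristic by $d/dt=X_j$. By (2.12), $d\phi/dt\ge\phi/2$, so it spends a time $t\le T_2$ in the far region. It enters through $\phi=\phi_2$ or $\tau=0$, where the bounds in (5.8) or (D3) hold. By Lemma 2.2 and (B3),
$$|X_AP+P|+\Big|X_BQ+Q+\frac{\alpha^2}\kappa\Big|+\Big|X_A\log E-\frac{\alpha^2}\kappa\Big|\lesssim K_2^2E_3+C_*\varepsilon .$$
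For $c_2$ and $\varepsilon$ small, the resulting bound integrates to at most $1$ over $[0,T_2]$. Since $K_2\ge\alpha^2/\kappa$, we obtain $|P|,|Q|\le K_2+1$ and $\log E\le\log E_2+\alpha^2T_2/\kappa+1$. ∎

## 6. Proof of the main theorem

We first show that gravity remains weak.

**Lemma 6.1.** *Under (B0)–(B3), $\Theta+\varrho\le C_*\varepsilon^2r^\delta(1+r)^{-3}$.*

*Proof.* By Lemmas 4.1 and 5.2 and (B3), $E\le C_*$ everywhere. Every backward $A$-characteristic reaches the initial cone, at some $r_0\ge1$. Along it, (2.3), (2.12) and Lemma 3.2 give
$$\frac{dA}{d\tau}=\frac{NR}r(\gamma_A-\alpha^2E)\le C\varepsilon Rr^{\delta-1}\le C\varepsilon R^\delta,\qquad \Big|\frac{dr}{d\tau}\Big|=NR\,|\kappa E-1+\mu|\le C_*R .$$
Both bounds are integrable in $\tau$. By (D0), it follows that
$$e^{2qA}\le2\varepsilon^2r_0^{-3}\le C_*\varepsilon^2(1+r)^{-3}.$$
The claim now follows from (2.1), since $q>1$. ∎

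*Proof of Theorem 2.4.* **The set $\mathcal O_\varepsilon$.** It is open because it is defined by strict bounds on continuous functionals of the data.

To construct data in it, take any smooth solution as in the theorem, for instance a Friedmann solution. Dilate it by a factor $1/R_0$ about the central point. Then (I) holds for small $R_0$, and $\rho_-=O(R_0^2)$. Set $\Sigma=\varepsilon/2$ and define $A_+,B_+$ by (2.10). The compatibility condition is one linear equation for $Q$ at $r=1$. With $P=0$, the calculation in Lemma 4.2 shows that its solution has $F=F_0$, where $F_0=O(\varepsilon)$.

We prescribe $P$ and $Q$ as follows, and recover $A$ and $E$ from $\partial A=P$ and $\partial\log E=Q-P$.

- In the layer, we take $P=0$ and $F=F_0$. The resulting ODE for $E$ is solvable up to $\phi_1$ by Lemma 4.1.
- In the intermediate region, we keep $f_A$ and $f_B$ equal to their values at $\phi_1$. Then (D2) holds by (5.5), since $\omega$ increases. The ODE is solvable up to $\phi_2$ by Lemma 5.2 and (5.6).
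- In the far region, we interpolate $P$ and $Q$ linearly to the constant $-\frac32$ over a short interval. Then (D3) holds by (5.8).

For large $r$, $e^{2qA}$ is a multiple of $r^{-3q}$. For fixed $\varepsilon$, we therefore have $\sup r^3e^{2qA}\le C(\varepsilon)\rho_-(0,1)$. So (D0) holds once $R_0$ is small enough.

**(i).** At $\tau=0$, the bounds (B1)–(B3) hold strictly by (D1)–(D3). Lemmas 4.1 and 5.2 then give $E\le C_*$, so (B0) holds strictly by (D0) and (2.1). Proposition 3.1 provides a local solution.

As long as (B0)–(B3) hold, they hold strictly, by Lemmas 3.2, 4.2 and 6.1 and Propositions 4.3, 5.3 and 5.4. On bounded $\tau$-intervals, $\Sigma$ is bounded below by Lemma 4.2, and so $Q$ is bounded in the layer. The continuation criterion is thus satisfied, and the solution exists for all $\tau\ge0$.

By Lemma 2.3 it solves (1.1). The stated bounds follow from (B0) and Lemma 3.2. By (2.2), $N$ and $r\mu$ have finite limits as $r\to\infty$. Finally, near any point with $u=0$ and $r>0$ we are in the far region. There (B3) and (2.3) bound the $u$- and $r$-derivatives of $A$ and $B$.

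**(ii).** By Lemma 4.2, $R^{-m}\Sigma$ has a finite positive limit. Also $w$ converges, so $\rho_-$ and $E_-$ have positive limits along the shock. The three limits now follow from (2.8) and
$$\Gamma^2=\frac{(1+s)^2}{4s},\qquad \mathrm{Ric}_{ab}\mathrm{Ric}^{ab}=64\pi^2(1+3k^2)\rho^2 .$$

By (4.1), $X_B\xi\gtrsim1$ in the layer. For large $\tau$, a backward $B$-characteristic from a point with $\xi\le M$ therefore meets the shock within $\tau$-time $O(M)$. Along it $D=O_M(R^\delta)$. Lemma 4.2 and (4.2) then give $F=O_M(R^\delta)$ for $\xi\le M$. Hence
$$\frac{d}{d\xi}\log\frac E\Sigma=\frac{\Sigma(Q-P)}{1-\phi}=\frac b{E/(\kappa\Sigma)-1+\lambda\xi}+O_M(R^\delta).$$
Since $E/\Sigma=h(0)+O(R^\delta)$ at $\xi=0$, Grönwall's inequality gives the claim for $E$. The claim for $\rho$ follows from (2.1) and $A-A_+=O(\phi)$.

**(iii).** Let $\gamma$ be one of the geodesics in the statement, and write $\gamma'=\zeta\underline L$, with $\zeta=1$ initially. Along it,
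$$\frac{dr}{du}=-\frac{N(1-\mu)}2,\qquad \frac{d\log\zeta}{du}=\frac{N\Omega}{2r}.$$
So $r\ge1$ and $\zeta=1+O(\varepsilon)$ for all $u\in[-2,0)$. The affine length is
$$\int_{-2}^0\frac N{2\zeta}\,du=1+O(\varepsilon)\le2 .$$

Suppose that $\gamma$ had a future endpoint $x$ in a globally hyperbolic extension. Consider the shock curve with the same angular coordinates as $\gamma$, and fix a point $x_0$ on it. Each later point of this timelike curve is joined to $\gamma$ by an outgoing radial light ray. All these points therefore lie in the compact set $J^+(x_0)\cap J^-(x)$. By (ii), $\rho$ is unbounded there, so the extension does not have locally bounded density. ∎

## Appendix A. The reduced equations and the junction conditions

*Proof of Lemma 2.1.* Let $\mathbf G$ be the Einstein tensor, and let $\operatorname{tr}$ denote the trace on the $(u,r)$-plane. For the metric (1.2) we have the standard identities
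$$\mathbf G(L,L)=\frac{2\,\partial\log N}{r^2},\qquad d(r\mu)=r^2(\mathbf G-g\operatorname{tr}\mathbf G)(\cdot,\nabla r).\tag{A.1}$$
Now $g(L,\underline L)=-2$ and $\nabla r=\frac12((1-\mu)L-\underline L)$, while $T(L,L)=(1+k)\rho/E$ and $T(L,\underline L)=(1-k)\rho$. Evaluating (A.1) on $L$ gives (2.2).

For radial vectors $X$, write $\nabla_XL=\varpi(X)L$, so that $\nabla_X\underline L=-\varpi(X)\underline L$. Then
$$r\varpi(L)=\partial\log N=\Theta,\qquad r\varpi(\underline L)=N^{-1}\partial\big(N(1-\mu)\big)=\Omega .$$
Put $c=\sqrt k$, $y=-\frac12\log E$, $\psi=\frac1{2q}\log\rho$ and $\mathbf n=\frac12(e^{-y}L-e^y\underline L)$. Since $\nabla_XU=(\varpi(X)-Xy)\mathbf n$ and $\frac1{2q}=\frac c{1+k}$, the Euler equations are
$$U\psi+c\big(\varpi(\mathbf n)-\mathbf ny\big)+\frac{2c}rUr=0,\qquad c\,\mathbf n\psi+\varpi(U)-Uy=0 .$$
Their difference and sum are
$$(U\mp c\mathbf n)(\psi\pm y)=\pm\varpi(U\mp c\mathbf n)-\frac{2c}rUr .$$
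We have $2r(U-c\mathbf n)=(1+c)e^yX_A$, $2r(U+c\mathbf n)=(1-c)e^yX_B$ and $2Ur=e^y(E-1+\mu)$. Hence
$$X_A(\psi+y)=\Omega+\kappa E\Theta+\alpha(1-\mu-E),$$
$$X_B(\psi-y)=-\Omega-\frac{E\Theta}\kappa+\frac\alpha\kappa(1-\mu-E).$$
Adding $\alpha X_j\log r$ gives (2.3). ∎

*Proof of Lemma 2.3.* We write the interior metric in the coordinate $u$. By (2.11), the glued metric is continuous.

In the exterior, $\mathbf D=\mathbf G-8\pi T$ is divergence-free. By Lemma 2.1, its radial part is $d\,L^\flat\otimes L^\flat$ for some function $d$. The $L$-component of $\operatorname{div}\mathbf D=0$ shows that the angular part of $\mathbf D$ vanishes. The other component is a homogeneous linear ODE for $d$ along $L$.

Let $Z=\underline L+\Sigma L$ be the tangent to the shock. The components of $(T-g\operatorname{tr}T)(Z,\cdot)$ are, up to continuous factors, the fluxes (2.7). They are therefore continuous across the shock. So is $Z(r\mu)$, by (2.11). The second identity in (A.1) now gives $d=0$ on the shock, and hence everywhere.

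It remains to exclude a surface layer in the curvature. By the junction conditions [13], it suffices that the second fundamental form of the shock agree on both sides. Its angular part depends only on $\mu$ and $\Sigma$. Its remaining component depends only on $\Sigma$, $Z\Sigma$ and
$$r\varpi(Z)=\Omega+\Sigma\Theta=\mu+8\pi r^2\rho\,\frac{k-v}{1+v}.$$
This is continuous, because $\rho(k-v)/(1+v)$ equals the second flux in (2.7) minus $1+k$ times the first. ∎

## Appendix B. Proof of (5.7)

In the intermediate region, all the error terms in Lemma 2.2 and (2.12) are $O(C_*\varepsilon)$. The functions $f_A,f_B$ are polynomials in the bounded variables $\phi,E,P,Q$. It therefore suffices to compute with the errors omitted. We write
$$f_A=\phi P+(1-\phi)E\Pi,\qquad f_B=\phi Q+(1-\phi)\frac{EQ-\alpha^2}\kappa,\qquad I=(1-\phi)\alpha^2\Big(\frac1\kappa+E\Big).$$
Then $f_A-f_B=\nu_AP-\nu_BQ+I$, and (2.6) becomes
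$$(1-\phi)X_A\log E=I-(\nu_B-\nu_A)Q,\qquad (1-\phi)X_B\log E=I-(\nu_B-\nu_A)P .$$
By the chain rule and (2.4),
$$\begin{aligned}X_Af_A&=\nu_A(P-E\Pi+X_AP)+(1-\phi)E\Pi\,X_A\log E\\&=E\Pi\big[-\nu_A(Q-P)+I-(\nu_B-\nu_A)Q\big]=E\Pi\,(f_A-f_B).\end{aligned}$$
Similarly, by (2.5),
$$\begin{aligned}X_Bf_B&=\nu_B\Big(Q-\frac{EQ-\alpha^2}\kappa+X_BQ\Big)+(1-\phi)\frac{EQ}\kappa X_B\log E\\&=\frac{EQ}\kappa\big[-\nu_B(Q-P)+I-(\nu_B-\nu_A)P\big]=\frac{EQ}\kappa(f_A-f_B).\qquad∎\end{aligned}$$
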